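\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
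\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\title{Rational maps and fibrations of very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a very general principally polarized complex abelian variety of large dimension $n$, and let $\alpha<\frac17$. We determine all generically finite dominant rational maps from $A$ of degree at most $\exp(n^{\alpha})$: up to birational equivalence, they are isogenies, possibly followed by a Kummer quotient. We also show that the fibres of a non-constant rational map from $A$ cannot be covered by curves of gonality at most $\exp(n^\alpha)$. In particular the fibering gonality of $A$ grows faster than any polynomial in $n$.
\end{abstract}

\maketitle

\section{Introduction and notations}

A complex abelian variety $A$ has some obvious finite quotients, namely those by finite groups of transformations $x\mapsto\pm x+a$. They are the abelian varieties isogenous to $A$ and their Kummer varieties. There are many other dominant rational maps from $A$, for instance onto projective space, but the usual constructions give maps whose degree is very large compared with $\dim A$. Similarly, $A$ can be rationally fibred in curves in many ways, but the usual constructions give curves of very large gonality. It is natural to ask whether this is unavoidable when $A$ is very general.

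We show that it is, in a range which is superpolynomial in the dimension. In the following statements we fix $0<\alpha<\frac17$, and $n$ is larger than a constant depending only on $\alpha$.

\begin{theorem}\label{thm:main}
Let $A$ be a very general principally polarized abelian variety of dimension $n$, and let $f\colon A\dashrightarrow Z$ be a dominant rational map of degree at most $\exp(n^\alpha)$ onto an $n$-dimensional variety. Then $f$ is birationally equivalent to the quotient of $A$ by a finite group of transformations $x\mapsto\pm x+a$.
\end{theorem}

\begin{theorem}\label{thm:fibres}
Let $A$ be as above, and let $\varphi\colon A\dashrightarrow S$ be a non-constant rational map. Then $A$ is not covered by a family of curves which are contracted by $\varphi$ and have gonality at most $\exp(n^\alpha)$.
\end{theorem}

Recall that the \emph{fibering gonality} of a variety is the least gonality of the general fibre of a rational fibration in curves \cite{Voi22}.

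\begin{corollary}\label{cor:main}
The fibering gonality of $A$ is larger than $\exp(n^\alpha)$, and so is the degree of any dominant rational map from $A$ onto a uniruled $n$-fold.
\end{corollary}

These questions come from the study of measures of irrationality \cite{BDELU}. The fibering gonality lies between the covering gonality and the degree of irrationality. Alzati and Pirola \cite{AP} proved that an abelian $n$-fold has degree of irrationality at least $n+1$, and for a very general one Colombo, Martin, Naranjo and Pirola \cite{CMNP} obtained $\frac{3n+1}{2}$. Voisin \cite{Voi18} proved that the covering gonality of a very general abelian $n$-fold tends to infinity with $n$, and Martin \cite{Mar} that it is at least $\frac23n+1$. This gives a linear lower bound for the fibering gonality. Corollary \ref{cor:main} shows that its growth is not even polynomial.

Theorem \ref{thm:main} makes no assumption on the target, and so it lists all subfields of small index of $\bC(A)$ containing $\bC$. It is closer in spirit to the rigidity results for rational maps and self-correspondences of varieties of general type in \cite{BP,LM}. Some condition on $n$ is needed, since a very general abelian surface has a rational map of degree at most $4$ onto $\bP^2$ \cite{Che}.

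We do not use rational equivalence of zero-cycles. Our main tool is an inequality of Castelnuovo--Severi type with an arbitrarily small constant (Theorem \ref{thm:ample}). For a curve $C\subset A$ of geometric genus $g$ and gonality $d\leq\exp(n^\alpha)$ it reads
$$2g-2+2d\leq\eps\,\theta\cdot C .$$
Inequalities of this kind usually come from a line bundle whose sections separate the fibres of the pencil. By combining the lower bound of Engel and Schreieder \cite{ES} for the degree of curves with the method of Angehrn and Siu \cite{AS}, we find such a bundle, but it only gives a large constant. To make the constant small we specialize $A$ to a variety $A_0$ with many homomorphisms to a smaller abelian variety. A randomly chosen homomorphism has a good chance of separating two given points, while it retains a much smaller part of the degree of a given curve.

The inequality is then compared with a lower bound for the genus, which follows from the theorem of Ein and Lazarsfeld \cite{EL} on pluri-theta divisors. For Theorem \ref{thm:main} we also use the Severi inequality of Barja and Zhang \cite{Bar,Zha}.

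We do not claim that the exponent $\frac17$ is optimal, and we treat only principal polarizations. The method does not bound the gonality of an arbitrary curve in $A$, because multiplication by an integer increases the degree of a curve without increasing its geometric genus.

In Section \ref{sec:hilb} we express the inequality on the Hilbert scheme of points and study its behaviour under homomorphisms (Lemma \ref{lem:projection}). In Section \ref{sec:separation} we separate finite subschemes (Proposition \ref{prop:separation}). In Section \ref{sec:special} we construct $A_0$ and prove Theorem \ref{thm:ample}. Section \ref{sec:proofs} contains the proofs of the results stated above.

We work over $\bC$ and write ppav for principally polarized abelian variety. A theta divisor is denoted by $\Theta$ and its class by $\theta$. For numerical divisor classes, $M\leq M'$ means that $M'-M$ is pseudo-effective. The gonality of a curve is that of its normalization. All random variables take finitely many values, and $\bE$ denotes expectation.

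\section{Hilbert schemes and ramification divisors}\label{sec:hilb}

In this section we introduce two classes on the Hilbert scheme, relate them to ramification, and give a criterion to compare them.

Let $(A,\theta)$ be a ppav and let $p$ be the projection from the universal subscheme to $\Hilb^d(A)$. We set
$$\delta=-c_1(p_*\cO),\qquad \eta=c_1(p_*\cO(\Theta))-c_1(p_*\cO).$$
For $q\gg0$ the class $q\eta-\delta=c_1(p_*\cO(q\Theta))$ is ample, since it defines the embedding of $\Hilb^d(A)$ in a Grassmannian.

\begin{lemma}\label{lem:ramification}
Suppose that $\eps\eta-2\delta$ is nef on $\Hilb^d(A)$. Let $f\colon X\to Z$ be a surjective, generically finite morphism of degree $d$ between smooth projective varieties, with ramification divisor $R\sim K_X-f^*K_Z$. If $\nu\colon X\to A$ is a morphism which is injective on the general fibre of $f$, then
$$f_*R\leq\eps\,f_*\nu^*\theta .$$
\end{lemma}

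\begin{proof}
The fibres of $f$ define a rational map $u\colon Z\dashrightarrow\Hilb^d(A)$. Pulling back $\eps\eta-2\delta$ to a resolution of $u$ and pushing forward to $Z$, we get a pseudo-effective class $\eps u^*\eta-2u^*\delta$.

To compute it we may remove a subset of codimension two from $Z$, and so assume that $u$ is a morphism and that $f$ is finite and flat. The corresponding family $Y\subset A\times Z$ is the image of $X$, and $X\to Y$ is birational. Thus $u^*\eta=f_*\nu^*\theta$. Moreover $p_*\cO_Y\subseteq f_*\cO_X$ is an inclusion of bundles of the same rank, and the discriminant gives $f_*R=-2c_1(f_*\cO_X)$. Hence $2u^*\delta-f_*R$ is effective.
\end{proof}

Nefness is tested on curves. By a \emph{family of length $d$} we mean a closed subscheme $Y\subset A\times T$ which is finite and flat of degree $d$ over a smooth connected projective curve $T$. It may be reducible and non-reduced. The degrees of $\delta$ and $\eta$ on $T$ are
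$$\delta(Y)=-\deg p_*\cO_Y\qquad\text{and}\qquad\theta\cdot Y,$$
where the intersection number is taken with the fundamental cycle of $Y$.

\begin{definition}
A line bundle $L$ on a projective variety $X$ \emph{separates schemes of length $d$} if $H^0(X,L)\to H^0(\xi,L_{|\xi})$ is surjective for every finite subscheme $\xi$ of length at most $d$.
\end{definition}

This property passes to exterior tensor products, because a finite subscheme of a product is contained in the product of its images.

The next lemma is our basic estimate. Its hypothesis involves only the points of the generic fibre, and not its scheme structure.

\begin{lemma}\label{lem:projection}
Let $\Phi\colon A\to A'$ be a homomorphism of abelian varieties, and let $L$ be a line bundle on $A'$ which separates schemes of length $d$. Let $Y\subset A\times T$ be a family of length at most $d$. Suppose that any two points of the geometric generic fibre of $Y$ with the same image under $\Phi$ differ by a torsion point. Then
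$$\delta(Y)\leq\Phi^*L\cdot Y.$$
\end{lemma}

\begin{proof}
\emph{Step 1: $\Phi$ is the identity.} The bundle $p_*(L_{|Y})$ is globally generated, and by Riemann--Roch its degree is $L\cdot Y-\delta(Y)$. So this number is non-negative.

\emph{Step 2: $\Phi$ is injective on the points of the geometric generic fibre.} Let $Y'\subset A'\times T$ be the scheme-theoretic image of $Y$. Consider the algebras
$$\cA_0=p_*\cO_{Y'}\subseteq\cA_1\subseteq\cA=p_*\cO_Y,$$
where $\cA_1$ is the saturation of $\cA_0$ in $\cA$. We work in the analytic topology. For general $t\in T$ the map $Y_t\to Y'_t$ is bijective, so the fibre of $\cA_0$ at $t$ contains all idempotents of the fibre of $\cA$. Since $\cA/\cA_1$ is locally free, every idempotent local section of $\cA$ lies in $\cA_1$. Thus $\cA_1$ contains the locally constant functions on $Y$.

Locally over $T$, the map $Y\to A$ lifts to the universal cover $\bC^n$ of $A$, and the linear coordinates give local sections $z_1,\dots,z_n$ of $\cA$. Another lift changes them by locally constant functions. Therefore the $\cA_1$-submodule $\cF_i\subseteq\cA$ generated by the monomials of degree at most $i$ in the $z_j$ is globally defined. For the same reason, each monomial of degree $i$ defines a global section of $\cF_i/\cF_{i-1}$, and these sections generate it over $\cA_1$. Each algebra $\cO_{Y_t}$ is generated by its idempotents and the $z_j$, so $\cF_i=\cA$ for $i\gg0$. The $\cF_i$ are algebraic by GAGA.

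Refining this filtration, we obtain a finite filtration of $\cA$ whose graded pieces $Q_a$ are quotients of $\cA_1$. The image of $\cA_0$ in $Q_a/\mathrm{torsion}$ is $p_*\cO_{Y_a}$ for a family $Y_a\subseteq Y'$, and it coincides with $Q_a$ at the generic point of $T$. It follows that $\deg Q_a\geq-\delta(Y_a)$ and that $\sum_a[Y_a]=(\Phi\times\id)_*[Y]$. By Step 1,
$$\delta(Y)\leq\sum_a\delta(Y_a)\leq\sum_aL\cdot Y_a=\Phi^*L\cdot Y.$$

\emph{Step 3: the general case.} The torsion points which occur in the hypothesis generate a finite subgroup $F\subseteq\ker\Phi$. Let $\pi\colon A\to A/F$ be the quotient and $Y''\subset A/F\times T$ the image of $Y$. Step 2 applies to the map $A/F\to A'$ and to every family contained in $Y''$.

The sheaf $\pi_*\cO_A$ is a direct sum of torsion line bundles $P_a$, so $(\pi\times\id)_*\cO_Y$ is a quotient of $\bigoplus_a\cO_{Y''}\otimes P_a$. It therefore has a filtration with graded pieces $\cO_{Y_a}\otimes P_a$, for closed subschemes $Y_a\subseteq Y''$. Twisting by $P_a$ does not change the degree of the direct image on $T$, and dividing by torsion does not increase it. We conclude by summing over $a$ as before.
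\end{proof}

\section{Separation of finite subschemes}\label{sec:separation}

In this section we show that on a very general ppav of dimension $m$, a multiple of $\Theta$ which is quadratic in $m$ separates schemes of almost exponential length.

Engel and Schreieder prove that, on a very general ppav of dimension $m$, the least positive algebraic multiple of $\theta^k/k!$, for $k<m$, grows at least exponentially with $k$. The class of a curve is an integral multiple of $\theta^{m-1}/(m-1)!$, and we need only the following consequence.

\begin{theorem}[\cite{ES}]\label{thm:ES}
There is $c_0>0$ such that, for all large $m$, every curve $C$ on a very general ppav of dimension $m$ satisfies $\theta\cdot C\geq e^{c_0m}$.
\end{theorem}

We first treat reduced subschemes. The argument is that of Angehrn and Siu \cite{AS} (see also \cite[Section 10.4]{Laz}). We include it because we need the dependence on the number of points.

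\begin{lemma}\label{lem:points}
Let $(B,\theta)$ be a ppav of dimension $m$ such that
\begin{equation}\label{eq:degrees}
\theta^j\cdot W>d\,(j/8)^j
\end{equation}
for every irreducible subvariety $W\subseteq B$ of dimension $j\geq1$. Then any $d$ distinct points impose independent conditions on $|y\Theta|$, for every integer $y>8m$.
\end{lemma}

\begin{proof}
Otherwise, let $\Sigma$ be a minimal set of at most $d$ points imposing dependent conditions. A section of $y\Theta$ which vanishes at all points of $\Sigma$ but one then vanishes on $\Sigma$.

Call an effective $\bQ$-divisor $D$ \emph{admissible} if $(B,D)$ is not klt at any point of $\Sigma$, and the set $\Sigma_D\subseteq\Sigma$ of points where it is log canonical is non-empty. Suppose that $D\equiv c\theta$ is admissible and $c\leq8m$. Then no $x\in\Sigma_D$ is isolated in the non-klt locus $\Nklt(D)$. Indeed, Nadel vanishing would otherwise give a section of $y\Theta$ which is non-zero at $x$ and vanishes on the rest of $\Nklt(D)$.

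To reach a contradiction, we construct for $i=1,\dots,m$ an admissible divisor of class $c\theta$ with $c\leq8i$, whose non-klt locus has dimension at most $m-i$ at each point of $\Sigma_D$. For $i=1$, condition \eqref{eq:degrees} with $W=B$ gives a $\bQ$-divisor of class $8\theta$ with multiplicity larger than $m$ at every point of $\Sigma$. We multiply it by the largest of its log canonical thresholds at these points.

Suppose that $D$ has been constructed for some $i<m$. Let $V$ be the union of the irreducible components of $\Nklt(D)$ which meet $\Sigma_D$. They all have positive dimension. For each $x\in\Sigma_D$ choose a component $W_x\ni x$. Choose also a smooth pointed curve $(U,0)$ and maps $u\mapsto x(u)\in W_x$, with $x(0)=x$, such that $x(u)$ is a general point of $W_x$ for $u\neq0$.

Fix $q_0$ such that for every component $W$ of $V$ there is a section $t_W$ of $q_0\Theta$ vanishing on the other components but not on $W$. Let $q\gg0$ and $j=\dim W$. By \eqref{eq:degrees} and a dimension count, for $u\neq 0$ there is a non-zero section $s_W(u)$ of $(8q-q_0)\Theta_{|W}$ with multiplicity at least $jq+1$ at all the points $x(u)$ for which $W_x=W$. After shrinking $U$ and rescaling, we can take $s_W(u)$ regular in $u$ with $s_W(0)\neq0$. Lift these sections to $B$ by a fixed linear splitting of the restriction map, and set
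$$s(u)=r+\sum_Wt_Ws_W(u),\qquad G(u)=\tfrac1q\operatorname{div}s(u)\equiv8\theta,$$
where $r\in H^0(\cI_V(8q\Theta))$ is general. The divisor $G=G(0)$ contains no component of $V$.

We claim that for small rational $\tau>0$ the divisor $(1-\tau)D+G$ is not klt at any $x\in\Sigma_D$. Let $W=W_x$. On a log resolution of $(B,D)$ there is a divisor $E$ of log discrepancy zero mapping onto $W$. For $u\neq0$, take a general point of $E$ over $x(u)$. Near this point, an equation of $E$ and the pull-backs of $j$ functions which give local coordinates on $W$ are part of a coordinate system. Let $v$ be the monomial valuation with weights $jq+1,1,\dots,1$ in these $j+1$ coordinates. Then $v(G(u))\geq j+\frac1q$, while the log discrepancy of $v$ for $(1-\tau)D$ is $j+\tau(jq+1)\ord_ED$. So $(1-\tau)D+G(u)$ is not klt at $x(u)$, for small $\tau$ independent of $u$. The claim follows by semicontinuity \cite[Corollary 9.5.39]{Laz}.

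For small $\tau$, the divisor $(1-\tau)D$ is klt at the points of $\Sigma_D$ and is not log canonical at the other points of $\Sigma$. Let $b\in(0,1]$ be the largest of the log canonical thresholds of $G$ with respect to $(1-\tau)D$ at the points of $\Sigma_D$. Then $D'=(1-\tau)D+bG$ is admissible and $\Sigma_{D'}\subseteq\Sigma_D$. Near these points $D'$ is klt outside $G$. It is also klt outside $V$, by Bertini's theorem and the generality of $r$. Hence $\Nklt(D')$ is locally contained in $V\cap\operatorname{Supp}G$, which has dimension at most $m-i-1$.
\end{proof}

\begin{proposition}\label{prop:separation}
Let $0<\rho<1$ and let $m$ be large in terms of $\rho$. Let $B$ be a product of very general ppav's whose dimensions lie in $[m,2m)$, with the product polarization. Then $32m^2\Theta$ separates schemes of length $d=\lfloor\exp(m^\rho)\rfloor$.
\end{proposition}

\begin{proof}
We may assume that there is only one factor, of dimension $m'$. We check \eqref{eq:degrees} with $d+1$ in place of $d$. Put $\lambda=\log(d+1)$. If $j\geq\lambda$, the integrality of $\theta^j/j!$ and the inequality $e^2<8$ give
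$$\theta^j\cdot W\geq j!>(j/e)^j>e^j(j/8)^j\geq(d+1)(j/8)^j.$$
If $j<\lambda$, we cut $W$ with $j-1$ general translates of $\Theta$. Theorem \ref{thm:ES} then gives $\theta^j\cdot W\geq e^{c_0m}>e^\lambda\lambda^\lambda$ for large $m$. By Lemma \ref{lem:points}, any $d+1$ points impose independent conditions on $|16m\Theta|$.

Let now $\xi\subset B$ have length at most $d$. The sections of $16m\Theta$ vanishing on $\xi$ form a subspace of codimension at most $d$, so they have at most $d$ common zeros. Therefore $m'$ general such sections define a finite complete intersection $\xi'\supseteq\xi$. The divisors $(32m^2-16mi)\Theta$ are ample for $0\leq i\leq m'$. The Koszul resolution thus gives $H^1(\cI_{\xi'}(32m^2\Theta))=0$, and the statement follows.
\end{proof}

\section{Abelian varieties with many projections}\label{sec:special}

In this section we construct the special variety $A_0$ and deduce the inequality announced in the introduction. We start with its combinatorial part.

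\begin{definition}
A random vector $v$ in a Euclidean space $V$ is of \emph{type $(\gamma,\kappa)$} if the scalar product of any two of its values (equal or not) is an integer, and for every non-zero $w\in V$
$$\bE\langle v,w\rangle^2\leq\gamma|w|^2\qquad\text{and}\qquad\Prob\left(\langle v,w\rangle\neq0\right)\geq\kappa .$$
\end{definition}

We want $\gamma/\kappa$ to be small. The first vectors in the next proof come from second order Reed--Muller codes, and are familiar from the Barnes--Wall lattices (see \cite{CS}). The others are needed to reach every dimension $n$.

\begin{lemma}\label{lem:vectors}
Let $k=4^l$ with $l\geq1$, and let $0\leq i\leq t$. In dimension $k^i(k-1)^{t-i}$ there is a random vector of type $\left((2/\sqrt k)^t,36^{-t}\right)$.
\end{lemma}

\begin{proof}
The tensor product of independent random vectors of types $(\gamma,\kappa)$ and $(\gamma',\kappa')$ has type $(\gamma\gamma',\kappa\kappa')$. Indeed its second moment form is the tensor product of the two second moment forms, and the probability bound follows by contracting a non-zero tensor with one factor at a time. So it is enough to obtain the type $(2/\sqrt k,1/36)$ in dimensions $k$ and $k-1$.

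Let $Q$ be a uniformly random polynomial function of degree at most two on $\bF_2^{2l}$, and set
$$v=k^{-1/4}\left((-1)^{Q(x)}\right)_{x\in\bF_2^{2l}}\in\bR^k .$$
The square of $\sum_x(-1)^{Q(x)}$ is either $0$ or $k\,2^r$, where $r$ is the dimension of the radical of the alternating form associated with $Q$. Since $r$ is even, the sum is divisible by $\sqrt k$. Hence the scalar products of the values of $v$ are integers.

Any four distinct points of $\bF_2^{2l}$ impose independent conditions on polynomials of degree at most two. So any four of the signs $(-1)^{Q(x)}$ are independent and uniform, which gives
$$\bE\langle v,w\rangle^2=k^{-1/2}|w|^2,\qquad\bE\langle v,w\rangle^4\leq3k^{-1}|w|^4 .$$
By Cauchy--Schwarz, a non-zero real random variable $X$ satisfies $\Prob(X\neq0)\geq(\bE X^2)^2/\bE X^4$. Thus $v$ has type $(1/\sqrt k,1/3)$.

Let $v_0$ be the value of $v$ at $Q=0$, so that $|v_0|^2=\sqrt k$. With an independent copy $v'$ of $v$, put
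$$v''=\langle v',v_0\rangle v-\langle v,v_0\rangle v'\in v_0^\perp .$$
Its values are integral combinations of those of $v$. Take a non-zero $w\in v_0^\perp$ and let $\sigma^2=k^{-1/2}|w|^2$. The variables $\langle v,v_0\rangle$ and $\langle v,w\rangle$ are orthogonal, with second moments $1$ and $\sigma^2$. So $\bE\langle v'',w\rangle^2=2\sigma^2$, and the triangle inequality in $L^4$ gives $\bE\langle v'',w\rangle^4\leq(2\sqrt3\,\sigma)^4=144\sigma^4$. Hence $v''$ has type $(2/\sqrt k,1/36)$.
\end{proof}

\begin{proposition}\label{prop:special}
Let $k=4^l$ with $l\geq 1$, and let $t,m,n$ be positive integers with $n\geq(t+1)(m+k)k^t$. Put $\gamma=(2/\sqrt k)^t$ and $\kappa=36^{-t}$. There are a ppav $(A_0,\theta_0)$ of dimension $n$, a product $(B,\theta_B)$ of very general ppav's with dimensions in $[m,2m)$, and a random homomorphism $\phi\colon A_0\to B$ such that:
\begin{enumerate}
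\item the class $\gamma\theta_0-\bE\,\phi^*\theta_B$ is nef;
\item $\Prob(\phi(x)\neq0)\geq\kappa$ for every non-torsion point $x\in A_0(K)$, where $K$ is any algebraically closed extension of $\bC$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider first a random vector $v$ of type $(\gamma,\kappa)$ in dimension $r$, and any ppav $(B,\theta_B)$. The values of $v$ span the space and have integral scalar products, so they generate an integral lattice $M$ of rank $r$.

A symmetric bilinear form $b$ on $M_\bR$ defines a real divisor class $b\otimes\theta_B$ on $M\otimes B\cong B^r$. This class is integral if $b$ is, nef if $b$ is positive semidefinite, and ample if $b$ is positive definite. In particular the scalar product defines a polarization. There is then an isogeny $\pi\colon M\otimes B\to A_0$ onto a ppav with $\pi^*\theta_0=\langle\,,\rangle\otimes\theta_B$ \cite[Section 23]{Mum}.

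Let $\phi\colon A_0\to B$ be the dual of $x\mapsto\pi(v\otimes x)$ with respect to the principal polarizations. Then $\phi\circ\pi=\langle v,\cdot\rangle\otimes\id_B$, and so
$$\pi^*\left(\gamma\theta_0-\bE\,\phi^*\theta_B\right)=\left(\gamma\langle\,,\rangle-\bE\langle v,\cdot\rangle^2\right)\otimes\theta_B$$
is nef. A non-torsion point $x\in A_0(K)$ lifts to a non-torsion element of $M\otimes B(K)$. A suitable group homomorphism $B(K)\to\bQ$ sends this element to a non-zero $w\in M_\bQ$, and $\phi(x)=0$ implies $\langle v,w\rangle=0$. So (1) and (2) hold, with $\dim A_0=r\dim B$.

Both properties pass to products of such triples $(A_0,B,\phi)$. It remains to obtain the dimension $n$. Let $r_i=k^i(k-1)^{t-i}$. Since $k-1$ is invertible modulo $k$, we can successively choose integers $m_0,\dots,m_{t-1}\in[m,m+k)$ such that $k^{i+1}$ divides $n-r_0m_0-\dots-r_im_i$ for each $i<t$. Then $n=\sum_{i=0}^tr_im_i$ for an integer $m_t$, and the bound on $n$ gives $m_t\geq m$. Each $m_i$ is a sum of integers in $[m,2m)$. For each of these summands we apply the construction to a very general ppav of that dimension and to the random vector of Lemma \ref{lem:vectors} in dimension $r_i$, and we take the product.
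\end{proof}

\begin{theorem}\label{thm:ample}
Let $0<\alpha<\frac17$ and $\eps>0$, and let $n$ be large in terms of $\alpha$ and $\eps$. If $A$ is a general ppav of dimension $n$, then $\eps\eta-2\delta$ is ample on $\Hilb^d(A)$ for all $d\leq\exp(n^\alpha)$.
\end{theorem}

\begin{proof}
Choose $\alpha<\beta<\frac17$. Since $3\beta<\frac{1-\beta}{2}$, we can fix $k=4^l$ so large that
\begin{equation}\label{eq:exponent}
3\beta<(1-\beta)\left(\tfrac12-\log_k72\right).
\end{equation}
Let $m=\lceil n^\beta\rceil$, and let $t$ be maximal with $(t+1)(m+k)k^t\leq n$. Then $k^t=n^{1-\beta+o(1)}$. Take $A_0$, $B$ and $\phi$ as in Proposition \ref{prop:special}.

Let $s=\lceil2n^\alpha/\kappa\rceil\leq3n^\alpha/\kappa$, and let $\Phi\colon A_0\to B^s$ be given by $s$ independent copies of $\phi$. Let $L$ be $32m^2$ times the product theta divisor of $B^s$. By Proposition \ref{prop:separation} with $\rho=\alpha/\beta$, it separates schemes of length $d$ for every $d\leq\exp(n^\alpha)$.

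Let $Y\subset A_0\times T$ be a family of such a length $d$. The probability that $\Phi$ identifies two points of the geometric generic fibre whose difference is not torsion is at most
$$\binom d2(1-\kappa)^s\leq\frac12 .$$
On the other hand $\Phi^*L\cdot Y$ is non-negative, with expectation at most $32m^2s\gamma\,\theta_0\cdot Y$. Hence some value of $\Phi$ satisfies the hypothesis of Lemma \ref{lem:projection} and has $\Phi^*L\cdot Y\leq64m^2s\gamma\,\theta_0\cdot Y$. We obtain
$$\delta(Y)\leq c_n\,\theta_0\cdot Y,\qquad c_n=192\,m^2n^\alpha\left(72/\sqrt k\right)^t .$$
By \eqref{eq:exponent}, $c_n$ tends to zero, so we may assume $c_n<\eps/2$.

Thus $c_n\eta-\delta$ is nef on $\Hilb^d(A_0)$. Since $q\eta-\delta$ is ample for $q\gg0$, the class $\frac\eps2\eta-\delta$ is ample. The classes $\eta$ and $\delta$ are defined, with rational coefficients, on the relative Hilbert scheme over the moduli space of ppav's with level structure, which is irreducible. Ampleness is an open condition in proper families \cite[Theorem 1.2.17]{Laz}, we may take $\eps$ rational, and there are finitely many $d$ to consider. The theorem follows.
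\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

Throughout this section $\eps=\frac1{10}$, and $A$ is a very general ppav of large dimension $n$. Thus $\End(A)=\bZ$ and $\NS(A)=\bZ\theta$. By Theorem \ref{thm:ample}, Lemma \ref{lem:ramification} applies in every degree $d\leq\exp(n^\alpha)$. We may also assume $\exp(n^\alpha)\leq2^n$.

We need two lower bounds for canonical classes.

\begin{lemma}\label{lem:lct}
Let $\mu\colon X\to A$ be a birational morphism, with $X$ smooth and projective. Let $D\equiv N\theta$ be a non-zero effective divisor on $A$, with strict transform $\widetilde D$. Then $\widetilde D+2NK_X-N\mu^*\theta$ is the class of an effective $\mu$-exceptional divisor.
\end{lemma}

\begin{proof}
Write $K_X=\sum a_iE_i$ and $\mu^*D=\widetilde D+\sum v_iE_i$, where the $E_i$ are the exceptional divisors, so that $a_i\geq1$. A translate of $D$ lies in $|N\Theta|$. By \cite[Proposition 3.5]{EL}, the pair $(A,\frac1ND)$ is therefore log canonical. This gives $v_i\leq N(a_i+1)\leq2Na_i$.
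\end{proof}

\begin{lemma}\label{lem:severi}
Let $a\colon Y\to A$ be a surjective, generically finite morphism of degree $r\leq2^n$ from a smooth projective variety. If $a$ is not birationally equivalent to an \'etale covering, then
$$a_*K_Y\cdot\theta^{n-1}\geq\frac r2\,n!.$$
\end{lemma}

\begin{proof}
Since $A$ is simple, $Y$ is of general type by \cite[Theorem 13]{Kaw}. We claim that $\chi(\omega_Y)>0$. By \cite{GL1,GL2}, the loci
$$\{P\in\Pic^0(A)\mid H^i(a_*\omega_Y\otimes P)\neq0\}$$
are finite unions of translates of abelian subvarieties, and they are proper subsets for $i>0$. In particular $\chi(\omega_Y)\geq0$. If $\chi(\omega_Y)=0$, all these loci are finite because $A$ is simple. The Fourier--Mukai transform of $a_*\omega_Y$ then has finite support, so $c_1(a_*\omega_Y)=\frac12a_*K_Y$ is numerically trivial. Hence $a$ has no branch divisor, and its Stein factorization is \'etale by purity. This proves the claim.

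The Severi inequality \cite{Bar,Zha} states that $\vol(K_Y)\geq2\,n!\,\chi(\omega_Y)$ for an $n$-fold of general type and maximal Albanese dimension. So $\vol(K_Y)\geq n!$. By Fujita approximation and the Khovanskii--Teissier inequality,
$$K_Y\cdot(a^*\theta)^{n-1}\geq\vol(K_Y)^{1/n}\,(r\,n!)^{1-1/n}\geq r^{1-1/n}\,n!\geq\frac r2\,n!.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d=\deg f$. We may assume that $Z$ is smooth and projective, and that $f$ is a morphism on a smooth projective model $\mu\colon X\to A$. Choose a dense open set $Z^\circ\subseteq Z$ such that $U=f^{-1}(Z^\circ)$ is finite and \'etale over $Z^\circ$, and is identified by $\mu$ with an open subset of $A$.

Let $Y_i$ be smooth compactifications of the connected components of $U\times_{Z^\circ}U$, with projections $a_i,b_i\colon Y_i\to A$. The degrees $d_i=\deg a_i$ add up to $d$. Let $\Theta'$ be a general translate of $\Theta$, and set
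$$D=\sum_ia_{i*}b_i^*\Theta'\equiv N\theta .$$

We first bound $N$. The class $H=f_*\mu^*\theta$ is big. As $\Theta'$ is general, every component of $\mu^*\Theta'$ and of $D$ meets $U$, and on $U$ we have $D=f^*f_*\Theta'$. Therefore $f_*\widetilde D\equiv dH$. Lemma \ref{lem:ramification} with $\nu=\mu$ gives $f_*K_X\leq dK_Z+\eps H$. Pushing forward the class in Lemma \ref{lem:lct}, we find
$$NH\leq dH+2N(dK_Z+\eps H).$$
If $N(1-2\eps)>d$, this makes $K_Z$ big, which is impossible because $Z$ is dominated by an abelian variety. So $N\leq d/(1-2\eps)=\frac54d$.

Next we apply Lemma \ref{lem:ramification} to $a_i\colon Y_i\to A$, with $\nu=b_i$. Since $K_A=0$, summing over $i$ gives
$$\sum_ia_{i*}K_{Y_i}\cdot\theta^{n-1}\leq\eps N\,n!\leq\frac d8\,n!.$$
All terms on the left are non-negative. By Lemma \ref{lem:severi}, the components for which $a_i$ is not birationally \'etale have total degree at most $d/4$. Each of the other components is birational to an abelian variety, on which $a_i$ and $b_i$ are isogenies up to translation.

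Any two points $x,x'$ in a fibre of $U\to Z^\circ$ determine a germ of biholomorphism $(A,x)\to(A,x')$ over $Z$. We call them equivalent if, in flat coordinates, this germ has the form
$$z\mapsto\lambda z+c\qquad\text{with }\lambda\in\bQ^* .$$
This is an equivalence relation on the fibre, and it is preserved by the monodromy. The monodromy is transitive, so all classes have the same size. Since $\End(A)=\bZ$, the previous paragraph shows that this size is at least $\frac34d$. Hence there is only one class.

Fix a point of the fibre, and consider the points $x'$ for which the germ from it to $x'$ has maximal $|\lambda|$. This subset does not depend on the point we fixed, because the multipliers $\lambda$ multiply under composition. It is therefore invariant under monodromy, and so it is the whole fibre. Thus $\lambda=\pm1$ for all the germs, and they extend to automorphisms $x\mapsto\pm x+a$ of $A$ over $Z$. We have found $d$ distinct such automorphisms, so $\bC(A)$ is a Galois extension of $\bC(Z)$ with a group of the required form.
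\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibres}]
We may assume that $S$ is projective, and that $\varphi$ is a surjective morphism on a smooth projective model $\mu\colon X\to A$. Suppose that a family as in the statement exists. Let $C\to X$ be the normalization of its general member, of genus $g$ and gonality $d\leq\exp(n^\alpha)$. We write $\theta\cdot C$ for the degree of $\mu^*\theta$ on $C$.

Since the family covers $X$, the normal sheaf of $C\to X$ is generically generated by global sections, so $K_X\cdot C\leq2g-2$. Lemma \ref{lem:ramification}, applied to a map $C\to\bP^1$ of degree $d$, gives $2g-2+2d\leq\eps\,\theta\cdot C$. Hence $K_X\cdot C\leq\eps\,\theta\cdot C$.

Let $D\equiv N\theta$ be the push-forward to $A$ of the preimage in $X$ of a general hyperplane section of $S$. Then $N>0$. As $C$ is general and contracted by $\varphi$, it is disjoint from $\widetilde D$ and not contained in the exceptional locus of $\mu$. Lemma \ref{lem:lct} now gives
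$$\theta\cdot C\leq2K_X\cdot C\leq2\eps\,\theta\cdot C .$$
This is a contradiction, since $\theta\cdot C>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first assertion is Theorem \ref{thm:fibres} for $\dim S=n-1$. The quotients in Theorem \ref{thm:main} are abelian varieties or Kummer varieties of dimension $n\geq2$. They have canonical singularities and torsion canonical class, so they are not uniruled. This proves the second assertion.
\end{proof}

\begin{thebibliography}{BDELU17}

\bibitem[AP92]{AP} A. Alzati and G. P. Pirola, \emph{On the holomorphic length of a complex projective variety}, Arch. Math. 59 (1992).

\bibitem[AS95]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[Bar15]{Bar} M. A. Barja, \emph{Generalized Clifford--Severi inequality and the volume of irregular varieties}, Duke Math. J. 164 (2015).

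\bibitem[BDELU17]{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld and B. Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. 153 (2017).

\bibitem[BP13]{BP} F. Bastianelli and G. P. Pirola, \emph{On dominant rational maps from products of curves to surfaces of general type}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem[Che19]{Che} N. Chen, \emph{Degree of irrationality of very general abelian surfaces}, Algebra Number Theory 13 (2019).

\bibitem[CMNP22]{CMNP} E. Colombo, O. Martin, J. C. Naranjo and G. P. Pirola, \emph{Degree of irrationality of a very general abelian variety}, Int. Math. Res. Not. (2022).

\bibitem[CS99]{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, third edition, Springer, 1999.

\bibitem[EL97]{EL} L. Ein and R. Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).

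\bibitem[ES26]{ES} P. Engel and S. Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894 (2026).

\bibitem[GL87]{GL1} M. Green and R. Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. 90 (1987).

\bibitem[GL91]{GL2} M. Green and R. Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991).

\bibitem[Kaw81]{Kaw} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LM23]{LM} R. Lazarsfeld and O. Martin, \emph{Measures of association between algebraic varieties, II: self-correspondences}, \'Epijournal G\'eom. Alg\'ebrique (2023).

\bibitem[Mar20]{Mar} O. Martin, \emph{On a conjecture of Voisin on the gonality of very general abelian varieties}, Adv. Math. 369 (2020).

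\bibitem[Mum70]{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Voi18]{Voi18} C. Voisin, \emph{Chow ring and gonality of general abelian varieties}, Ann. H. Lebesgue 1 (2018).

\bibitem[Voi22]{Voi22} C. Voisin, \emph{On fibrations and measures of irrationality of hyper-K\"ahler manifolds}, Rev. Un. Mat. Argentina 64 (2022).

\bibitem[Zha14]{Zha} T. Zhang, \emph{Severi inequality for varieties of maximal Albanese dimension}, Math. Ann. 359 (2014).

\end{thebibliography}

\end{document}
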